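\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{lem}[Thm]{Lemma}
\newtheorem{prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\numberwithin{equation}{section}
\def\C{\mathbb{C}}
\def\F{\mathcal{F}}
\def\V{\mathcal{V}}
\def\cO{\mathcal{O}}
\def\cH{\mathcal{H}}
\def\cS{\mathcal{S}}
\def\D{\mathbf{D}}
\def\p{\partial}
\def\bap{\bar{\partial}}
\def\vp{\varphi}
\def\ii{\mathrm{i}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title[Two-dimensional Landau--Ginzburg field theory]{$tt^*$ Geometry and Anomaly Formulas for Two-Dimensional Landau--Ginzburg Field Theory}
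\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a relevant or marginal deformation of a non-degenerate quasi-homogeneous polynomial on $\C^n$. We construct the Hamiltonian of the interacting two-dimensional $N=(2,2)$ field theory with superpotential $f$ on a circle, and prove that its reduction to the Schr\"odinger operator $\Delta_f$ is exact on ground states. At every coupling the number of ground states is the Milnor number, and the vacuum bundle, with its Berry connection and chiral fields, is isomorphic to the $tt^*$ geometry of $\Delta_f$. Under a growth condition which holds for homogeneous singularities, we also show that the genus 1 integral of Cecotti and Vafa converges, and we prove its anomaly formula.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Both $tt^*$ geometry and the singularity torsion come from a two-dimensional quantum field theory. In \cite{CV1,CV2}, Cecotti and Vafa studied the Landau--Ginzburg (LG) model of maps $\vp:S^1\to\C^n$, with a polynomial superpotential $f=f_0+\sum_iu^i\phi_i$ and formal Hamiltonian
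\begin{equation}\label{formal}
H=\oint\big(|\pi|^2+|\p_x\vp|^2+|df(\vp)|^2+\text{Dirac and Yukawa terms}\big).
\end{equation}
They argued that the ground states of $H$ correspond to the Jacobi ring of $f$, that their Berry connection obeys the $tt^*$ equations, and that this geometry is unchanged if one forgets the dependence of $\vp$ on $x$. At genus 1 they considered the metric
\begin{equation}\label{torus}
\lim_{t\to\infty}\Tr\big[(-1)^F\cO_{\phi_i}e^{-tH}\bar\cO_{\phi_j}e^{-tH}\big]=\tr C_i\bar C_{\bar j},
\end{equation}
where $F$ is the fermion number, $\cO_h=\oint h(\vp)$, and $C_i$ is the compression of $\cO_{\phi_i}$ to the ground states. Up to a contact term, they found a potential for it. In our normalization this is
\begin{equation}\label{K}
K=-\frac12\int_{\mathcal R}\frac{d\tau_1d\tau_2}{\tau_2}\Tr\big[(-1)^FF^2e^{2\pi\ii\tau_1P-2\pi\tau_2H}\big],
\end{equation}
where $P$ is the momentum and $\mathcal R=\{\tau=\tau_1+\ii\tau_2:\tau_2>0,\ |\tau_1|\le\frac12,\ |\tau|\ge1\}$.

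The geometric literature begins after the reduction to constant loops, which turns $H$ into the Laplacian $\Delta_f$ of $\bap_f=\bap+df\wedge$ on $\C^n$. Its Hodge theory is due to Klimek and Lesniewski \cite{KL1} and to Fan \cite{Fan}, who also established its $tt^*$ structure. Fan and Fang \cite{FF} defined the torsion $T^2(f)$, a quantum mechanical analogue of \eqref{K}, and Tang \cite{T} derived transgression and anomaly formulas for it. Tang and Yan \cite{TY1,TY2} have since matched the genus 0 and genus 1 invariants of $\Delta_f$ with those of Calabi--Yau hypersurfaces.

Much less is known about \eqref{formal} itself. For $n=1$, Jaffe, Lesniewski and Weitsman \cite{JLW1,JLW2,JL} constructed the model by functional integration and computed the index of its supercharge. The index gives only a lower bound for the number of ground states. Janowsky and Weitsman \cite{JW} proved equality, the \emph{vanishing theorem}, in the region where a cluster expansion converges. Building on these works, Ritter \cite{R} constructed the vacuum bundle and its connection. Jaffe \cite{J} computed an elliptic genus for twisted models, in which part of the supersymmetry is broken, and Klimek and Lesniewski \cite{KL2} computed the smooth cohomology of the supercharge at a fixed ultraviolet cutoff. To our knowledge, neither the vanishing theorem at arbitrary coupling nor the comparison of the vacuum geometries of $H$ and $\Delta_f$ has been proved, even for $n=1$.

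We prove both, for all $n$ and all weights. Let $f_0$ be non-degenerate and quasi-homogeneous of weight 1, with Milnor number $\mu$. Let $\phi_1,\dots,\phi_s$ be polynomials whose monomials have weight at most 1. Let $M\subset\C^s$ be the open set on which the weight 1 part of $f$ has an isolated critical point. We do not assume that $u$ is small. Changing the length of the circle amounts to rescaling $f$, so all lengths are covered. In Section 2 we define, on a fixed Fock space $\F$, the operators $H_\Lambda$ obtained by keeping the modes $|k|\le\Lambda$ in the superpotential.

\begin{Thm}[Existence]\label{exist}
As $\Lambda\to\infty$, with no counterterms, $H_\Lambda$ converges in the norm resolvent sense to a self-adjoint operator $H\ge0$ with compact resolvent, locally uniformly in $u\in M$. The four real supercharges converge in the same sense. On vectors of finite energy their limits satisfy the $N=(2,2)$ algebra \eqref{alg}, and the fields $\cO_h$, $\bar\cO_h$ are defined for every polynomial $h$. All regularizations in the sense of Definition \ref{cut} give the same $H$ and the same supercharges.
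\end{Thm}

\begin{Thm}[Vanishing Theorem]\label{vanish}
For every $u\in M$ we have $\dim\ker H=\mu$, and $F=0$ on $\ker H$.
\end{Thm}

Let $\Pi$ and $\Pi_f$ be the projections to $\ker H$ and to $\cH^n_u=\ker\Delta_f$. The $tt^*$ structure of $\Delta_f$ consists of the Hermitian bundle $\cH^n\to M$, its complex conjugation, and the operators $D_i=\Pi_f\p_i$, $\bar D_{\bar j}=\Pi_f\bap_{\bar j}$, $C_i=\Pi_f\phi_i$, $\bar C_{\bar j}=\Pi_f\bar\phi_j$. Our main result identifies it with the vacuum geometry of the field theory.

\begin{Thm}[Dimensional Reduction]\label{reduce}
There are canonical unitary maps $J:\cH^n_u\to\ker H$, compatible with the real structures, with the following property. For every smooth section $\alpha$ of $\cH^n$ the map $J\alpha:M\to\F$ is $C^1$, and for every polynomial $h$,
$$\Pi\p_i(J\alpha)=JD_i\alpha,\quad \Pi\bap_{\bar j}(J\alpha)=J\bar D_{\bar j}\alpha,\quad \Pi\cO_hJ\alpha=J\Pi_f(h\alpha),\quad \Pi\bar\cO_hJ\alpha=J\Pi_f(\bar h\alpha).$$
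In particular, the Berry connection of the field theory satisfies the $tt^*$ equations.
\end{Thm}

At genus 1 we need one more hypothesis: for some $\epsilon>0$, locally uniformly in $u$,
\begin{equation}\tag{$\star$}
|\p^\gamma f|\le C(1+|df|)^{1-\epsilon}\qquad\text{for all }|\gamma|\ge2.
\end{equation}
It holds if the largest weight is less than twice the smallest, hence for homogeneous $f_0$. Write $\Str=\Tr(-1)^F$ and $\sigma+\ii t=2\pi\tau$, and put
\begin{equation}\label{I}
I_{i\bar j}(\tau)=\int_0^t\Str\big[e^{\ii\sigma P}\cO_{\phi_i}e^{-t'H}\bar\cO_{\phi_j}e^{-(t-t')H}\big]dt'.
\end{equation}

\begin{Thm}[Anomaly Formula]\label{anomaly}
Assume $(\star)$. Then $\Tr e^{-tH}\le Ce^{C/t}$, the identity \eqref{torus} holds, and the integral \eqref{K} converges absolutely. As distributions on $M$,
$$\p_i\bap_{\bar j}K=\tr C_i\bar C_{\bar j}-\frac1{2\pi}\int_{\pi/3}^{2\pi/3}\frac{\p}{\p r}I_{i\bar j}(re^{\ii\vartheta})\Big|_{r=1}d\vartheta .$$
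\end{Thm}

The proofs use no functional integral and no expansion in the coupling. As in Witten's work \cite{W}, the supercharge $Q$ is an equivariant differential on loop space. The superpotential enters $Q$ only through a wedge product, so it drops out of the anticommutator of $Q$ with any $1$-form. The resulting Ward identities bound the non-constant modes \emph{independently of $f$}. These bounds suffice to remove the cutoff. Moreover, a change of cutoff changes $Q$ by a double commutator with supercharges. This is a version of the physical principle that $D$-terms do not affect the vacuum geometry \cite{CV1}. We make it quantitative, and obtain a spectral gap which is uniform all the way from $\Delta_f$ to $H$.

We work on the circle throughout, and we do not address the Wightman axioms or the infrared limit. Our cutoffs preserve all four supercharges. We do not compare them with the one used for $n=1$ in \cite{JLW2}.

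Section 2 sets up the models with cutoff, and Section 3 proves the moment estimates. Theorems \ref{exist}--\ref{anomaly} are proved in Sections 4--7 respectively. An eigenvalue count used in Section 7 is deferred to Appendix A.

\section{Background and Basic Definitions}

\subsection{The superpotential}
The coordinate $z^a$ has weight $q_a\in\mathbb Q\cap(0,\frac12]$, and $q_m$, $q_M$ are the smallest and largest weights. We use $a$ for target indices, $i,j$ for parameters and $k,l$ for Fourier modes. The positive constants $c,C,\delta$ may change from line to line, and are uniform for $u$ in a compact subset of $M$.

Choose an integer $\ell\ge1$ with all $\ell/q_a\in\mathbb Z$, and set $\rho(z)=(1+\sum_a|z^a|^{2\ell/q_a})^{1/2\ell}$. Then
\begin{equation}\label{rho}
|\p^\gamma f|\le C\rho^{1-q\cdot\gamma},\qquad|\bap\rho|\le C\rho,\qquad\sum_a\rho^{2q_a-2}|\p_af|^2\ge c-C\rho^{-\delta}.
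\end{equation}
For the last inequality, note that for $\rho\ge2$ the point $(\rho^{-q_a}z^a)_a$ stays in a compact subset of $\C^n\setminus0$, where the weight 1 part of $f$ has no critical point. In particular $1+|df|\ge c\rho^{1-q_M}\ge c|z|$, and $(\star)$ holds when $q_M<2q_m$.

\begin{Thm}[\cite{KL1}, see also \cite{Fan}]\label{QM}
Let $f$ be a polynomial such that $|df|\to\infty$ at infinity and $|\p^2f|\le\epsilon|df|^2+C_\epsilon$ for all $\epsilon>0$. Then $\ker\Delta_f$ consists of $n$-forms, and its dimension is that of the Jacobi ring of $f$.
\end{Thm}

By \eqref{rho} this applies for all $u\in M$, and the dimension is $\mu$.

\subsection{The supersymmetry algebra}
We write $\oint=\frac1{2\pi}\int_0^{2\pi}dx$, and $|\cdot|_{L^2}$ for the corresponding norm.

\begin{Def}\label{cut}
A \emph{cutoff} is a finitely supported sequence $\chi=(\chi_k)_{k\in\mathbb Z}$, with $\chi_0=1$, which is a non-increasing function of $|k|$. The \emph{sharp cutoff} $[\Lambda]$ is the indicator of $|k|\le\Lambda$, and a subscript or superscript $\Lambda$ refers to it. A \emph{regularization} is a sequence of cutoffs $\chi(\Lambda)$ supported in $|k|\le C\Lambda$ with $1-\chi_k(\Lambda)\le C|k|/\Lambda$. We put
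$$|\chi-\chi'|_*=\sup_{k\ne0}|\chi_k-\chi'_k|/|k|.$$
\end{Def}

The cutoffs form the convex hull of the sharp ones, and $|\chi(\Lambda)-[\Lambda]|_*\le C/\Lambda$ for a regularization.

Let $X_L=\C^{n(2L+1)}$ have coordinates $\vp_k^a$, $|k|\le L$, and write $z=\vp_0$. A sum over $k$ includes the sum over $a$ when $a$ is not displayed. For $\chi$ supported in $|k|\le L$ define
$$\Phi_\chi(x)=\sum_k\chi_k\vp_ke^{\ii kx},\qquad\cO^\chi_{h,m}=\oint e^{-\ii mx}h(\Phi_\chi),\qquad\cO_h^\chi=\cO^\chi_{h,0},\qquad W=W_\chi=\cO_f^\chi.$$
Let $\F_L$ be the space of $L^2$ forms on $X_L$, with $d\vp_k,d\bar\vp_k$ orthonormal. Let $\theta_k=d\vp_k\wedge$ and $\bar\theta_k=d\bar\vp_k\wedge$, with adjoints $\iota_k$, $\bar\iota_k$. Subscripts on $W$ denote derivatives $\p_k=\p/\p\vp_k$. The vector field $V=\sum k\vp_k\p_k$ kills $W$, by rotation invariance. The supercharges, momentum and fermion number are
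\begin{align*}
Q&=\bap+\iota_V+dW\wedge=\sum(\bar\theta_k\bap_k+k\vp_k\iota_k+W_k\theta_k),\\
S&=\p-\iota_{\bar V}+d\bar W\wedge=\sum(\theta_k\p_k-k\bar\vp_k\bar\iota_k+\overline{W_k}\,\bar\theta_k),\\
P&=\sum k(\vp_k\p_k-\bar\vp_k\bap_k+\theta_k\iota_k-\bar\theta_k\bar\iota_k),\qquad F=\sum F_k,\quad F_k=\bar\theta_k\theta_k+\iota_k\bar\iota_k.
\end{align*}
A direct computation gives
\begin{equation}\label{alg}
\begin{gathered}
Q^2=S^2=\{Q,S^\dag\}=0,\qquad\{Q,Q^\dag\}=\{S,S^\dag\}=H,\qquad\{Q,S\}=P,\\
[F,Q]=-S^\dag,\qquad[F,S^\dag]=-Q,
\end{gathered}
\end{equation}
and $H$, $P$ commute with all these operators. Here
\begin{equation}\label{H}
\begin{gathered}
H=H_\chi=H_B+H_F+|dW|^2+Y+Y^\dag,\\
H_B=\sum(-\p_k\bap_k+k^2|\vp_k|^2-|k|),\quad H_F=\sum(kF_k+|k|),\quad Y=\sum W_{kl}\theta_l\bar\iota_k.
\end{gathered}
\end{equation}
Both $H_B$ and $H_F$ are non-negative, and the constants $\mp|k|$ cancel. The operators $b_k=(\theta_k+\bar\iota_k)/\sqrt2$ and $c_k=(\theta_k-\bar\iota_k)/\sqrt2$ satisfy the canonical anticommutation relations, and
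\begin{equation}\label{bc}
F_k=b_k^\dag b_k-c_k^\dag c_k,\qquad Y=\sum W_{kl}c_lb_k.
\end{equation}
They are the modes of the two components of a Dirac field, so \eqref{H} is the mode expansion of \eqref{formal}. The operator $(-1)^{F+n}$ is the parity of the form degree. For $L=0$ we get $Q=\bap_f$, $S=\p_f:=\p+d\bar f\wedge$ and $H=\Delta_f$. For a holomorphic function $g$,
\begin{equation}\label{chiral}
[Q,g]=[S^\dag,g]=0,\qquad[S,g]=dg\wedge,\qquad[Q,\bar g]=d\bar g\wedge.
\end{equation}

The \emph{real supercharges} are $Q+Q^\dag$, $\ii(Q-Q^\dag)$, $S+S^\dag$ and $\ii(S-S^\dag)$. Each is a symmetric first order operator on Euclidean space with constant principal symbol. By Chernoff's theorem \cite{Ch}, all powers of such an operator are essentially self-adjoint on $C_c^\infty$. Each has square $H$. Let $\Pi_E$ be the spectral projection of $H$ for $[0,E]$, and $\V_E$ its range. It follows that $\V_E$ consists of smooth forms, and that $Q,Q^\dag,S,S^\dag$ preserve $\V_E$ and have norm at most $\sqrt E$ on it.

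\subsection{The Fock space}
A mode $k\neq0$ which does not occur in $W$ is free. Its Hamiltonian has spectrum $|k|\mathbb Z_{\ge0}$, and the unique ground state
$$\Omega_k=\bigwedge_a(|k|/\pi)^{1/2}e^{-|k||\vp_k^a|^2}\big(1-\sgn(k)\,d\bar\vp^a_k\wedge d\vp^a_k\big)$$
has momentum $0$ and fermion number $-n\sgn k$. Embed $\F_L$ in $\F_{L+1}$ by wedging with $\Omega_{L+1}\wedge\Omega_{-L-1}$, and let $\F$ be the completion of the union. For fixed $\chi$ the above operators are compatible with these embeddings, so they act on $\F$ and are reduced by $\F_L$ for large $L$. We have $H_\chi\ge L+1$ on $\F_L^\perp$. Hence every statement about $\V_E\subset\F$ can be checked on $X_L$ for large $L$.

\section{Ward Identities and Moment Estimates}

In this section $\chi$ is any cutoff, $E\ge1$, and $\V_E$ belongs to $H_\chi$. For a function $A$ on $X_L$ put
$$\la A\ra_E=\sup\Big\{\int|A||\psi|^2:\psi\in\V_E,\ \|\psi\|\le1\Big\},\qquad\|A\|_{p,E}=\la|A|^p\ra_E^{1/p}.$$
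These quantities obey the inequalities of Minkowski and H\"older. Constants do not depend on $L$, $E$ or the cutoffs, unless this is indicated.

Let $T=\sum(\eta_k\theta_k+\xi_k\iota_k)$ have smooth coefficients, and let $|T|$ be its pointwise operator norm. The anticommutator
\begin{equation}\label{QT}
\{Q,T\}=\sum_k(k\vp_k\eta_k+W_k\xi_k)+\sum_l\bar\theta_l(\bap_lT)
\end{equation}
has order zero. If $\xi=0$, it does not involve $W$.

\begin{lem}[Ward inequality]\label{ward}
If $\re\{Q,T\}\ge A-B$ pointwise, with functions $A,B\ge0$, then
$$\la A\ra_E\le\la B\ra_E+2\sqrt E\,\la|T|\ra_E.$$
\end{lem}
\begin{proof}
Assume that the right side is finite. Take $0\le\beta\le1$ smooth with compact support, equal to $1$ on the ball of radius $R$, and with $|\bap\beta|\le1/R$. For a unit vector $\psi\in\V_E$,
$$\la\psi,\beta\{Q,T\}\psi\ra=\la Q^\dag\psi,\beta T\psi\ra+\la\psi,\beta TQ\psi\ra-\la\psi,\bap\beta\wedge T\psi\ra.$$
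Since $Q\psi$ and $Q^\dag\psi$ lie in $\V_E$, the Cauchy--Schwarz inequality bounds this by $(2\sqrt E+1/R)\la|T|\ra_E$. Let $R\to\infty$.
\end{proof}

\begin{lem}\label{block}
Let $\mathcal I$ be a set of modes with $2^\nu\le|k|<2^{\nu+1}$. Fix $a$, and let $w(x)=\sum_{k\in\mathcal I}\vp_k^ae^{\ii kx}$. For every integer $p\ge1$,
$$\Big\la\oint|w|^{2p}\Big\ra_E^{1/2p}\le\sqrt{2p}+3\sqrt{2^{-\nu}E}.$$
\end{lem}
\begin{proof}
We first check finiteness. Let $r^2=1+\sum_{k\ne0}|\vp_k|^2$ and $T=r^{m-2}\sum_{k\ne0}k^{-1}\bar\vp_k\theta_k$. Then $|T|\le r^{m-1}$ and $\{Q,T\}=r^m+O_{L,m}(r^{m-2})$. By Lemma \ref{ward} and induction, $\la r^m\ra_E<\infty$ for all $m$.

Now let $A=\oint|w|^{2p}$ and $T=\frac1p\sum_{k\in\mathcal I}k^{-1}(\p_kA)\theta_k$. By Euler's identity,
$$\{Q,T\}=A+\frac1p\sum_{k,l\in\mathcal I}k^{-1}(\p_k\bap_lA)\,\bar\theta_l\theta_k.$$
The matrix $\p_k\bap_lA=p^2\oint|w|^{2p-2}e^{\ii(k-l)x}$ is positive semi-definite, with trace at most $2^{\nu+1}p^2A^{1-1/p}$. By the singular value decomposition, the norm of $\sum m_{kl}\bar\theta_l\theta_k$ is at most the trace norm of $(m_{kl})$. So the second term has norm at most $2pA^{1-1/p}$. Also $|\p_kA|\le pA^{1-1/2p}$, so $|T|\le2^{(1-\nu)/2}A^{1-1/2p}$. For $y=\la A\ra_E^{1/2p}$, Lemma \ref{ward} and H\"older's inequality give $y^2\le2p+3\sqrt{2^{-\nu}E}\,y$. The claim follows.
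\end{proof}

\begin{prop}\label{mom}
Let $\chi',\chi''$ be cutoffs supported in $|k|\le\Lambda$, where $2\le\Lambda\le L$. They need not be related to $\chi$. Let $1\le p<\infty$ and $m\in\mathbb Z$. Let $h$ be a polynomial on $\C^n$, and $h_2$ a polynomial on $\C^n\times\C^n$ vanishing on the diagonal. Then, with $C$ depending on $p,h,h_2$ but not on $m$,
\begin{enumerate}
\item[(a)] $\big\|\,|h(\Phi_{\chi'})|_{L^2}\big\|_{p,E}\le C(E\log\Lambda)^C$;
\item[(b)] $\|\cO^{\chi'}_{h,m}\|_{p,E}\le CE^C$;
\item[(c)] $\big\|\oint e^{-\ii mx}h_2(\Phi_{\chi'},\Phi_{\chi''})\big\|_{p,E}\le C|\chi'-\chi''|_*^{1/2}(E\log\Lambda)^C$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: the estimates with $\Phi$ replaced by $\tilde\Phi=\Phi-z$.} For a sharp cutoff, $\tilde\Phi$ is a sum of $O(\log\Lambda)$ blocks as in Lemma \ref{block}. This gives (a) for sharp cutoffs, and the bounds on $\tilde\Phi$ extend to all cutoffs by convexity.

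For (c), call the integral $g$ and write $h_2(y,y')=\sum_a(y^a-y'^a)h_a(y,y')$. Put
$$\eta=\sum_{k\ne0}\sum_a\frac{\chi_k'-\chi_k''}{k}\Big(\oint e^{\ii(k-m)x}h_a(\tilde\Phi_{\chi'},\tilde\Phi_{\chi''})\Big)\theta^a_k.$$
The coefficients are holomorphic, so $\{Q,\eta\}=g$. Bessel's inequality and (a) give
$$\|\,|\eta|\,\|_{2p,E}\le C|\chi'-\chi''|_*(E\log\Lambda)^C,\qquad\|\,|dg|\,\|_{2p,E}\le C(E\log\Lambda)^C.$$
For an integer $p$ and $T=|g|^{2p-2}\bar g\,\eta$ we have $\{Q,T\}=|g|^{2p}+p|g|^{2p-2}d\bar g\wedge\eta$. The moments of $g$ are finite by (a). Hence Lemma \ref{ward} and H\"older's inequality give
$$\|g\|_{2p,E}^2\le p\|\,|dg|\,\|_{2p,E}\|\,|\eta|\,\|_{2p,E}+2\sqrt E\,\|g\|_{2p,E}\|\,|\eta|\,\|_{2p,E}.$$
This proves (c), as $|\chi'-\chi''|_*\le1$. For (b), telescope along the cutoffs $\chi'\cdot[2^\nu]$, $\nu\ge0$. Consecutive ones have distance at most $2^{-\nu}$, so (c) gives a convergent series. The first term is bounded by (a).

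\emph{Step 2: the constant mode.} Let $\Xi=1+\sum_{0<|\gamma|\le\deg f}|\oint\tilde\Phi_\chi^\gamma|$. By Step 1, $\|\Xi\|_{p,E}\le CE^C$ for every $p$. Taylor's formula and \eqref{rho} give
$$\frac{\p W}{\p z^a}=\oint\p_af(z+\tilde\Phi_\chi)=\p_af(z)+O(\rho^{1-q_a-q_m}\Xi).$$
For real $p>0$ take $T=\sum_a\rho^{p+2q_a-2}\,\overline{\p_af(z)}\,\iota_0^a$. Its coefficients and their first derivatives are $O(\rho^{p-1/2})$. By \eqref{QT} and \eqref{rho}, $\re\{Q,T\}\ge c\rho^p-C\rho^{p-\delta}\Xi$, with $\delta\le\frac12$ independent of $p$. Therefore
$$\la\rho^p\ra_E\le C\sqrt E\,\la\rho^{p-\delta}\Xi\ra_E.$$
We have $\rho^{p-\delta}\Xi\le\rho^{p-\delta/2}+\Xi^{p'}$ for large $p'$. So induction in steps of $\delta/2$ shows that all $\la\rho^p\ra_E$ are finite. H\"older's inequality then gives
\begin{equation}\label{zero}
\|\rho\|_{p,E}\le CE^C.
\end{equation}

Finally, expand $h(z+y)$ and $h_2(z+y,z+y')$ in powers of $z$. The coefficients of the second expansion vanish for $y=y'$. Step 1, \eqref{zero} and H\"older's inequality finish the proof.
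\end{proof}

By linearity, the constants are uniform for $h,h_2$ in bounded sets of polynomials of bounded degree.

\begin{Cor}\label{schwartz}
The operator $H_\chi$ has compact resolvent. For fixed $L$, the space $\cS$ of Schwartz forms on $X_L$ equals $\bigcap_m\operatorname{Dom}H_\chi^m$. The norms $\|(H_\chi+1)^m\psi\|$ define its topology, locally uniformly in $(\chi,u)$.
\end{Cor}
\begin{proof}
Lemma \ref{block} and \eqref{zero} give $\||\vp|^p\Pi_E\|\le C_LE^C$. Summing over dyadic ranges of $E$, we get $\||\vp|^p\psi\|\le C_L\|(H+1)^m\psi\|$ for large $m$. Since $H$ is a flat Laplacian plus a matrix of polynomials, elliptic estimates then bound each Schwartz seminorm by one of these norms. The converse is clear. Compactness follows from Rellich's lemma.
\end{proof}

\section{Removal of the Cutoff}

The difference of two supercharges with large cutoffs is not small on any fixed vector. Only its matrix elements between states of low energy are small. The next lemma shows that this suffices.

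\begin{lem}\label{compare}
Let $\D,\D'$ be self-adjoint, with $R=(\D-\ii)^{-1}$ and $R'=(\D'-\ii)^{-1}$. Let $\Pi_E,\Pi_E'$ be the spectral projections of their squares, and assume that their ranges lie in both domains. Suppose that for some $\kappa\geq0$ and all $E\ge1$,
$$\|(\D-\D')\Pi_E\|+\|(\D-\D')\Pi'_E\|\le\alpha E^\kappa,\qquad\|\Pi_E'(\D-\D')\Pi_E\|\le\beta E^\kappa.$$
Then $\|R-R'\|\le(2\alpha+4)\beta^\delta$, where $\delta=(4\kappa^2+2\kappa+1)^{-1}$.
\end{lem}
\begin{proof}
We may assume $0<\beta\le1$. We have $(R-R')\Pi_E=R'(\D'-\D)\Pi_ER$. Split $R'$ at the energy $E_1=E^{2\kappa+1}$ to get
$$\|(R-R')\Pi_E\|\le\beta E_1^\kappa+\alpha E^\kappa E_1^{-1/2}.$$
By taking adjoints, the same bound holds for $\Pi'_E(R-R')$. Also $\|(1-\Pi_E')(R-R')(1-\Pi_E)\|\le2E^{-1/2}$. Hence $\|R-R'\|\le2\beta E^{\kappa(2\kappa+1)}+(2\alpha+2)E^{-1/2}$. Take $E=\beta^{-2\delta}$.
\end{proof}

Let $\D_\chi$ be one of the four real supercharges on $\F$, and $R_\chi=(\D_\chi-\ii)^{-1}$.

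\begin{prop}\label{holder}
If $\chi,\chi'$ are supported in $|k|\le\Lambda$ with $\Lambda\ge2$, then
$$\|R_\chi-R_{\chi'}\|\le C(\log\Lambda)^C|\chi-\chi'|_*^\delta.$$
Moreover $R_\chi$ is norm continuous in $u$.
\end{prop}
\begin{proof}
Take $\D=Q+Q^\dag$ and $g=W_{\chi'}-W_\chi$. Then $\D_{\chi'}-\D_\chi$ is the sum of $dg\wedge$ and its adjoint. By Bessel's inequality and Proposition \ref{mom}(a), we may take $\alpha=C(\log\Lambda)^C$ in Lemma \ref{compare}. Let $\psi$ and $\psi'$ be unit vectors of energy at most $E$ for $H_\chi$ and $H_{\chi'}$ respectively. By \eqref{chiral},
$$\la\psi',dg\wedge\psi\ra=\la S_\chi^\dag\psi',g\psi\ra-\la\bar g\psi',S_\chi\psi\ra.$$
Here $\|S_\chi\psi\|\le\sqrt E$ and $\|S_\chi^\dag\psi'\|\le\sqrt E+\|\,|dg|\psi'\|$. Proposition \ref{mom}(c) bounds $\|g\psi\|$ and $\|\bar g\psi'\|$. For the adjoint term, exchange $\chi$ and $\chi'$. Thus we may take $\beta=C(\log\Lambda)^C|\chi-\chi'|_*^{1/2}$. The other supercharges are treated in the same way, using $d\bar g\wedge=[Q,\bar g]$ for those built from $S$. For a change of $u$ at fixed cutoff, part (a) allows $\alpha=\beta=C_\Lambda|u-u'|$.
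\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Apply Proposition \ref{holder} to $[\Lambda]$ and $[\Lambda']$ with $\Lambda\le\Lambda'\le2\Lambda$, and sum over dyadic scales. We obtain a compact operator $R$, continuous in $u$, with
\begin{equation}\label{rate}
\|R_\Lambda-R\|\le C\Lambda^{-\delta}.
\end{equation}
By the same proposition, every regularization has this limit.

We claim that $R$ is injective. Let $\psi$ be a compactly supported smooth form on some $X_L$. For the measure $|\psi|^2$ on $X_\Lambda$, $\Lambda>L$, the variable $\Phi_\Lambda(x)-\Phi_L(x)$ is Gaussian with variance $O(\log\Lambda)$. Hence $\|\D_\Lambda\psi\|\le C_\psi(\log\Lambda)^C$. If $R\xi=0$, then by \eqref{rate}
$$|\la\psi,\xi\ra|=|\la(\D_\Lambda+\ii)\psi,R_\Lambda\xi\ra|\le C_\psi(\log\Lambda)^C\Lambda^{-\delta}\|\xi\|\longrightarrow0.$$
Such $\psi$ are dense, so $\xi=0$.

The identity $R-R^\dag=2\ii RR^\dag=2\ii R^\dag R$ holds in the limit. So $R=(\D-\ii)^{-1}$ for a self-adjoint $\D$ with compact resolvent. Since $(H_\Lambda+1)^{-1}=R_\Lambda R_\Lambda^\dag$, the operators $H_\Lambda$ converge to $H=\D^2$ at the rate \eqref{rate}, whichever supercharge we started from. If $E$ is not an eigenvalue of $H$, then $\Pi_E^\Lambda\to\Pi_E$ and $\D_\Lambda\Pi_E^\Lambda\to\D\Pi_E$ in norm. The operators $P$ and $F$ do not depend on $\Lambda$, and their eigenspaces reduce every $H_\Lambda$. Hence \eqref{alg} passes to the limit on each $\V_E$.

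It remains to define the fields. Omit the indices $h,m$. Telescoping in Proposition \ref{mom}(c) gives, for all $\Lambda$ and all $\Lambda''\ge\Lambda'\ge2$,
$$\|(\cO^{\Lambda''}-\cO^{\Lambda'})\Pi_E^\Lambda\|\le CE^C\Lambda'^{-1/3}.$$
For fixed $\Lambda'$ we have $\cO^{\Lambda'}\Pi^\Lambda_E\to\cO^{\Lambda'}\Pi_E$, by part (b) and the inequality $\|\cO^{\Lambda'}\xi\|^2\le\|\xi\|\,\|\,|\cO^{\Lambda'}|^2\xi\|$. Therefore $\cO\psi=\lim\cO^{\Lambda'}\psi$ exists for $\psi\in\V_E$, and
\begin{equation}\label{fields}
\cO^\Lambda\Pi_E^\Lambda\to\cO\Pi_E\ \text{ in norm},\qquad\|\cO\Pi_E\|\le CE^C.
\end{equation}
The same holds for $\bar\cO$.
\end{proof}

\noindent\textbf{Remarks:} (1) The estimates are locally uniform in $u$. So all these limits remain valid if $u$ is replaced, at cutoff $\Lambda$, by a sequence $u_\Lambda\to u$.

(2) The identity $\{Q,\iota_k^a\}=\cO_{\p_af,-k}$ passes to the limit, as an identity of quadratic forms on $\V_E$. Thus the limit retains the local nonlinear interaction in every mode.

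\section{The Vanishing Theorem}

Consider a segment of cutoffs $\chi_t=(1-t)\chi+t\chi'$, $0\le t\le1$. A dot denotes $d/dt$. Put
\begin{equation}\label{eta}
w=\dot W=\oint df(\Phi_{\chi_t})\cdot(\Phi_{\chi'}-\Phi_\chi),\qquad\eta=\sum_{k\ne0}\sum_a\frac{\chi_k'-\chi_k}k\,\cO^{\chi_t}_{\p_af,-k}\,\theta_k^a.
\end{equation}
By \eqref{QT} and \eqref{chiral},
\begin{equation}\label{Dterm}
w=\{Q,\eta\},\qquad\dot Q=[S,\{Q,\eta\}].
\end{equation}
Since $\sum k^{-2}$ converges, Proposition \ref{mom}(b) gives $\la|\eta|^2\ra_1\le C$, \emph{uniformly in $\chi$ and $\chi'$}.

\begin{prop}\label{gap}
Let $\lambda_1(\chi)\le\lambda_2(\chi)\le\cdots$ be the eigenvalues of $H_\chi$ on $\F$. For all $m$ and all cutoffs $\chi,\chi'$,
$$\min(\lambda_m(\chi'),1)\le C\min(\lambda_m(\chi),1).$$
\end{prop}
\begin{proof}
Let $\D_t=Q+Q^\dag$ at the cutoff $\chi_t$, and $\nu(t)=\lambda_m(\chi_t)^{1/2}$. By Proposition \ref{holder}, $\nu$ is continuous. It is an eigenvalue of $\D_t$, because $(-1)^F$ anticommutes with $\D_t$.

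Fix $t$ with $\nu(t)\le1$ and let $t'\to t$. Let $\psi'$ be a unit eigenvector of $\D_{t'}$ for $\nu(t')$. Let $\psi$ be its projection to the eigenspace of $\D_t$ for $\nu(t)$, which is a fixed finite-dimensional space of Schwartz forms. Norm resolvent continuity gives $\|\psi'-\psi\|\to0$. Hence
$$(\nu(t')-\nu(t))\la\psi',\psi\ra=\la\psi',(\D_{t'}-\D_t)\psi\ra=(t'-t)\big(2\re\la\psi,\dot Q\psi\ra+o(1)\big).$$
By \eqref{Dterm}, $\la\psi,\dot Q\psi\ra$ is a sum of four terms $\pm\la\psi_1,\eta\psi_2\ra$. In each, $\psi_1$ and $\psi_2$ are obtained from $\psi$ by applying two supercharges in total. So they lie in $\V_1$, and $\|\psi_1\|\|\psi_2\|\le\nu(t)^2$. It follows that
$$\limsup_{t'\to t}\frac{|\nu(t')-\nu(t)|}{|t'-t|}\le8\nu(t)^2\la|\eta|\ra_1\le C\nu(t).$$
Thus $\min(\nu,1)$ is Lipschitz, with derivative at most $C\min(\nu,1)$ in absolute value. Gronwall's inequality finishes the proof.
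\end{proof}

\begin{proof}[Proof of Theorem \ref{vanish}]
At the cutoff $[0]$, the Hamiltonian is $\Delta_f$ plus the free Hamiltonian of the modes $k\ne0$. By Theorem \ref{QM}, $\lambda_\mu([0])=0<\lambda_{\mu+1}([0])$, and the latter is continuous in $u$. Proposition \ref{gap}, used in both directions, gives
\begin{equation}\label{unifgap}
\lambda_\mu(\chi)=0,\qquad\lambda_{\mu+1}(\chi)\ge c\qquad\text{for all cutoffs }\chi.
\end{equation}
Eigenvalues converge under norm resolvent convergence, so \eqref{unifgap} holds for $H$ as well.

The operator $F_0$ commutes with $\Delta_f$ and changes the degree by $\pm2$. By Theorem \ref{QM} it kills $\ker\Delta_f$. Hence $F=0$ on the ground states at the cutoff $[0]$. By \eqref{unifgap}, the ground state projection is norm continuous along segments of cutoffs, and it converges as $\Lambda\to\infty$. It commutes with the projection to $\ker F$, so the rank of the product of the two stays equal to $\mu$.
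\end{proof}

\section{$tt^*$ Geometry}

\subsection{Restriction to constant loops}
Fix $L$. Let $\Pi$ be the projection to $\ker H_\chi$, and $G$ the inverse of $H_\chi$ on the orthogonal complement, extended by zero. By \eqref{unifgap}, both are contour integrals of $(H_\chi-\zeta)^{-1}$ over a fixed small circle. By Corollary \ref{schwartz} these resolvents are equicontinuous on $\cS$. The resolvent identity then shows that they act smoothly in $(\chi,u)$ on $\cS$. So the spaces $\ker H_\chi$ form a smooth bundle of Schwartz forms.

Let $\jmath:\C^n\to X_L$ be the inclusion of the constant loops. Since $V$ vanishes there and $W\circ\jmath=f$,
$$\jmath^*Q=\bap_f\jmath^*,\qquad\jmath^*S=\p_f\jmath^*.$$
Put $\Omega=\bigwedge_{0<|k|\le L}\Omega_k$. Then $\omega_L=\jmath^*\Omega$ is a positive constant. Define
$$r=\omega_L^{-1}\Pi_f\jmath^*:\cS\longrightarrow\cH^n_u.$$
This map is compatible with increasing $L$, and it kills $Q\cS$ and $S\cS$. If $Q\xi=0$ then $\xi=\Pi\xi+QQ^\dag G\xi$, and similarly for $S$. Hence
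\begin{equation}\label{closed}
r\xi=r\Pi\xi\qquad\text{if }Q\xi=0\text{ or }S\xi=0.
\end{equation}

\begin{prop}\label{finite}
For every cutoff, $r:\ker H_\chi\to\cH^n_u$ is unitary. Its inverse $J_\chi$ satisfies the four identities of Theorem \ref{reduce}, with $\cO_h^\chi$ in place of $\cO_h$. Along every segment of cutoffs, $\Pi\frac d{dt}J_{\chi_t}=0$.
\end{prop}
\begin{proof}
Let $\psi_t\in\ker H_{\chi_t}$ be parallel, that is, $\Pi\dot\psi=0$. Then $\|\psi_t\|$ is constant. We show that $r\psi_t$ is constant too. Take $\eta$ as in \eqref{eta}, and put $B=\{S,\eta\}=d\eta\wedge$. The form $\eta$ is rotation invariant, so the Jacobi identity and \eqref{Dterm} give
$$\dot Q+[Q,B]=[P,\eta]=0.$$
Differentiating $Q\psi=0$, we find $Q(\dot\psi-B\psi)=0$. Also $\Pi B\psi=\Pi S\eta\psi=0$. By \eqref{closed}, $r\dot\psi=rB\psi$. This vanishes because $\jmath^*\eta=0$.

At the cutoff $[0]$ the ground states are $\alpha\wedge\Omega$ with $\alpha\in\cH_u^n$, and $r(\alpha\wedge\Omega)=\alpha$. Parallel transport from $[0]$ therefore shows that $r$ is unitary for every cutoff. The last assertion follows as well.

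Now let $(A,A_0)$ be $(\bap_{\bar j},\bap_{\bar j})$ or $(\cO_h^\chi,h)$. Then $[A,Q]=0$, $[A_0,\bap_f]=0$ and $\jmath^*A=A_0\jmath^*$. For a smooth section $\psi$ of $\ker H_\chi$ over $M$, the form $\omega_L^{-1}\jmath^*\psi-r\psi$ is $\bap_f$-exact, with a primitive smooth in $u$. By \eqref{closed},
$$r\Pi A\psi=rA\psi=\Pi_fA_0(\omega_L^{-1}\jmath^*\psi)=\Pi_fA_0r\psi.$$
For $(\p_i,\p_i)$ and $(\bar\cO^\chi_h,\bar h)$, use $S$ and $\p_f$ instead.
\end{proof}

\subsection{The vacuum bundle of the field theory}
\begin{proof}[Proof of Theorem \ref{reduce}]
Let $\psi$ be a family of ground states along a real path in $(\chi,u)$, and let $w=\dot W$. By \eqref{chiral}, $Q\dot\psi=-Sw\psi$ and $Q^\dag\dot\psi=S^\dag\bar w\psi$. Therefore
\begin{equation}\label{normal}
(1-\Pi)\dot\psi=G(Q^\dag Q+QQ^\dag)\dot\psi=-(Uw+U^\dag\bar w)\psi,\qquad U=GQ^\dag S,\quad\|U\|\le1.
\end{equation}
Apply this to $J_{\chi_t}\alpha$. Propositions \ref{finite} and \ref{mom}(c) give
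$$\|J_\chi-J_{\chi'}\|\le C(\log\Lambda)^C|\chi-\chi'|_*^{1/2}$$
for cutoffs supported in $|k|\le\Lambda$. So $J=\lim J_\Lambda$ exists, locally uniformly in $u$, and does not depend on the regularization. It is an isometry into $\ker H$, and it is onto by Theorem \ref{vanish}. The identities for $\cO_h$ and $\bar\cO_h$ pass to the limit by \eqref{fields}.

For a smooth section $\alpha$, Proposition \ref{finite} and \eqref{normal} give
$$\p_i(J_\Lambda\alpha)=J_\Lambda D_i\alpha-U_\Lambda\cO^\Lambda_{\phi_i}J_\Lambda\alpha,\qquad\bap_{\bar j}(J_\Lambda\alpha)=J_\Lambda\bar D_{\bar j}\alpha-U^\dag_\Lambda\bar\cO^\Lambda_{\phi_j}J_\Lambda\alpha.$$
By \eqref{unifgap}, $U_\Lambda\Pi_E^\Lambda\to U\Pi_E$ whenever $E$ is not an eigenvalue of $H$. Hence $U_\Lambda\to U$ and $U_\Lambda^\dag\to U^\dag$ strongly. The right sides thus converge along every sequence $u_\Lambda\to u$, that is, locally uniformly. So $J\alpha$ is $C^1$, and the two formulas hold in the limit. Applying $\Pi$, and using $\Pi U=\Pi U^\dag=0$, gives the identities for the connections.

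Finally, the real structure on $\F$ is complex conjugation composed with the reflection $\vp_k\mapsto\vp_{-k}$. It fixes $\Omega$ and exchanges $Q$ with $S$, so it preserves the ground states. The map $r$ intertwines it with the complex conjugation of $\cH^n$, and hence so does $J$.
\end{proof}

\begin{Ex}
Let $f=\frac13z^3-uz$. In the holomorphic frame $1,z$, the $tt^*$ metric of $\Delta_f$ is diagonal, with entries $g_0,g_1$ depending only on $|u|$ \cite{CV1}. Put $e^v=g_1/(|u|g_0)$ and $y=\frac83|u|^{3/2}$. The $tt^*$ equation becomes the Painlev\'e III equation $v''+v'/y=\sinh v$. By Theorem \ref{reduce}, the two ground states of the interacting cubic field theory satisfy
$$\tr(\Pi\cO_z\Pi\bar\cO_z\Pi)=2|u|\cosh v\big(\tfrac83|u|^{3/2}\big)\qquad\text{for all }u\ne0.$$
\end{Ex}

\section{Anomaly Formula}

In this section we assume $(\star)$. We write $H_\infty=H$ and $\F_\infty=\F$.

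\subsection{The heat trace}
The following is proved in Appendix A.

\begin{prop}\label{count}
There is $\kappa<1$ with the following property. For $2\le\Lambda\le\infty$ and $E\ge1$, the space $\V_E$ of $H_\Lambda|_{\F_\Lambda}$ has dimension at most $\exp(CE^\kappa)$, and $|F|\le CE^C$ on it. For $\Lambda=\infty$ one can take $\kappa=\frac12$.
\end{prop}

In particular $\Tr e^{-tH}\le Ce^{C/t}$. Extend $e^{-tH_\Lambda}|_{\F_\Lambda}$ by zero to $\F$. For $t>0$ the operators
\begin{equation}\label{trnorm}
F^2e^{-tH_\Lambda},\qquad\cO_h^\Lambda e^{-tH_\Lambda},\qquad\bar\cO_h^\Lambda e^{-tH_\Lambda}\qquad\text{converge in trace norm}.
\end{equation}
Indeed, their parts of bounded energy converge by Section 4, and their tails are uniformly small by Propositions \ref{count} and \ref{mom}(b). Put
$$Z=\Str\big[F^2e^{\ii\sigma P-tH}\big],\qquad w=\cO_{\phi_i},\qquad v=\bar\cO_{\phi_j}.$$

\begin{lem}\label{series}
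The function $I=I_{i\bar j}$ is smooth in $\tau$. Its analogues at cutoff $\Lambda$ converge to it pointwise and locally boundedly in $(u,\tau)$. As $t\to\infty$, the functions $Z$, $\p_tI-\tr C_i\bar C_{\bar j}$, $\p_t^2I$ and $\p_\sigma^2I$ decay exponentially, locally uniformly in $u$.
\end{lem}
\begin{proof}
Take an orthonormal joint eigenbasis $\psi_\alpha$ of $H,P,F$, with eigenvalues $E_\alpha,p_\alpha,F_\alpha$. Then
$$I=\sum_{\alpha,\beta}(-1)^{F_\alpha}e^{\ii\sigma p_\alpha}\la\psi_\alpha,w\psi_\beta\ra\la\psi_\beta,v\psi_\alpha\ra\,e_{\alpha\beta}(t),\qquad e_{\alpha\beta}(t)=\int_0^te^{-t'E_\beta-(t-t')E_\alpha}dt'.$$
Let $m=\min(E_\alpha,E_\beta)$. By the Cauchy--Schwarz inequality, the coefficients with $m\le E$ have absolute sum at most $CE^C\exp(CE^\kappa)$. The algebra \eqref{alg} gives $|P|\le H$, so $|p_\alpha|=|p_\beta|\le m$ in the non-zero terms. The function $-e_{\alpha\beta}$ is a divided difference of $E\mapsto e^{-tE}$. So for $t\ge t_0>0$ each of its $t$-derivatives is $O((1+t)e^{-tm/2})$. These bounds are uniform in the cutoff, and the integrand of $e_{\alpha\beta}$ is at most $e^{-tm}$. Smoothness follows, and convergence follows from \eqref{trnorm} by dominated convergence in $t'$.

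As $t\to\infty$, the terms with $m>0$ are exponentially small by \eqref{unifgap}. If exactly one energy is zero, then $p_\alpha=0$ and $e_{\alpha\beta}'=e^{-t\max(E_\alpha,E_\beta)}$. The terms with both energies zero add up to $t\tr C_i\bar C_{\bar j}$, by Theorems \ref{vanish} and \ref{reduce}. Finally $Z$ decays because $F=0$ on $\ker H$.
\end{proof}

\subsection{The transgression formula}
The algebra below follows \cite{CV2,BCOV} and, at momentum zero, \cite[Section 5]{T}.

\begin{Thm}[Transgression Formula]\label{trans}
For each $\tau$, as distributions on $M$,
$$\p_i\bap_{\bar j}Z=-2t\,(\p_\sigma^2+\p_t^2)I_{i\bar j}.$$
\end{Thm}
\begin{proof}
It suffices to prove this on $\F_\Lambda$. By \eqref{trnorm} and Lemma \ref{series}, it then holds in the limit as distributions in $(u,\tau)$, and both sides are continuous in $\tau$. By Corollary \ref{schwartz}, the heat operator on $\F_\Lambda$ has a Schwartz kernel, locally uniformly in $u$. This justifies Duhamel's formula and the cyclic permutations below. We restrict to the eigenspace $P=p$ and write $e=e^{-tH}$.

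Put $Q_\pm=(Q\mp S^\dag)/\sqrt2$. Then $[F,Q_\pm]=\pm Q_\pm$ and $\{Q_\pm,Q_\pm^\dag\}=H\mp p$, and all other anticommutators vanish. Moreover $\p_iQ_\pm^\dag=\bap_{\bar j}Q_\pm=0$, and
$$[Q_\pm,w]=[Q_\pm^\dag,v]=0,\qquad\p_iQ_\pm=\pm[Q_\mp^\dag,w],\qquad\bap_{\bar j}Q_\pm^\dag=\pm[v,Q_\mp].$$
Thus $\p_iH=\{Q_+^\dag,[Q_-^\dag,w]\}$ and $\bap_{\bar j}H=-\{Q_+,[Q_-,v]\}$. Let $A=Q_+^\dag Q_-^\dag$. Moving $Q_+^\dag$ and $Q_-^\dag$ around the trace gives
$$\p_i\Str(y^Fe)=-t(1-y)(1-y^{-1})\Str(y^FAwe).$$
Applying $(y\p_y)^2$ at $y=1$, we get
\begin{equation}\label{first}
\p_i\Str(F^2e)=2t\Str(Awe).
\end{equation}

Next we apply $\bap_{\bar j}$. We have $\bap_{\bar j}A=[v,Q_-Q_-^\dag]-[v,Q_+^\dag Q_+]$. Moving $Q_-$ and $Q_+$ around the trace gives
$$\Str\big((\bap_{\bar j}A)we\big)=\Str\big(v(H+p)we\big)+\Str\big((H-p)vwe\big)=\Str(vHwe)+\Str(Hvwe).$$
Let $v_{t'}=e^{-t'H}ve^{-(t-t')H}$. Since $[Q_+,A]=(H-p)Q_-^\dag$,
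\begin{align*}
\Str(Aw\,\bap_{\bar j}e)&=\int_0^t\Str\big(Aw\{Q_+,[Q_-,v_{t'}]\}\big)dt'\\
&=-\int_0^t\Str\big((H-p)Q_-^\dag w[Q_-,v_{t'}]\big)dt'=-\int_0^t\Str\big((H^2-p^2)wv_{t'}\big)dt'.
\end{align*}
On the other hand, $I_p(t)=\int_0^t\Str(wv_{t'})dt'$ satisfies
$$I_p''=-\Str(vHwe)-\Str(Hvwe)+\int_0^t\Str(H^2wv_{t'})dt'.$$
Hence $\bap_{\bar j}\Str(Awe)=-I_p''+p^2I_p$. Insert this in \eqref{first}, multiply by $e^{\ii\sigma p}$, and sum over $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{anomaly}]
The heat trace bound was obtained above. As $t\to\infty$, $we^{-tH}\to w\Pi$ and $ve^{-tH}\to v\Pi$ in trace norm. So \eqref{torus} follows from Theorems \ref{vanish} and \ref{reduce}. The integral \eqref{K} converges by Lemma \ref{series}. By Theorem \ref{trans},
$$\p_i\bap_{\bar j}K=\frac1{2\pi}\int_{2\pi\mathcal R}(\p_\sigma^2+\p_t^2)I_{i\bar j}\,d\sigma\,dt.$$
Apply the divergence theorem. The vertical sides cancel, because $P$ has integer spectrum. The end $t\to\infty$ contributes $\tr C_i\bar C_{\bar j}$, by Lemma \ref{series}. The arc $|\tau|=1$ contributes the remaining term.
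\end{proof}

\noindent\textbf{Remark:} The term $\tr C_i\bar C_{\bar j}$ is the one that appears in the anomaly formula of \cite{T} for $(-1)^n\log T^2(f)$. By \eqref{torus}, it is a torus correlator of the two-dimensional theory. The second terms of the two formulas arise differently, one from the limit $t\to0$ and the other from the arc $|\tau|=1$. We do not evaluate the latter, and we do not claim that $K$ equals $(-1)^n\log T^2(f)$.

\appendix
\section{The proof of Proposition \ref{count}}

We use the sharp cutoff $[\Lambda]$ on $\F$, with $2\le\Lambda<\infty$, and write $\Phi=\Phi_\Lambda$.

\begin{lem}\label{free}
Assume $(\star)$. There is an integer $p\ge2$ such that every unit vector $\psi\in\V_E$ satisfies
$$\la\psi,(H_B+H_F+|z|^2)\psi\ra\le E':=C\big(E+(\log\Lambda)^p+(E/\Lambda)^p\big).$$
\end{lem}
\begin{proof}
We first bound the Yukawa term pointwise. Let $\xi$ be a unit vector of the exterior algebra, and $\gamma_{lk}=\la\xi,c_lb_k\xi\ra$. The operator $\sum_lx_lc_l$ has norm $|x|$ and anticommutes with $b_k$. Hence
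$$\sum_l|\gamma_{lk}|^2\le\min(\|b_k\xi\|^2,\|b_k^\dag\xi\|^2),$$
and similarly with $b$ and $c$ exchanged. By \eqref{bc}, $kF_k+|k|$ equals $|k|(b_k^\dag b_k+c_kc_k^\dag)$ for $k>0$, and $|k|(b_kb_k^\dag+c_k^\dag c_k)$ for $k<0$. Therefore
$$\sum(1+|k|+|l|)|\gamma_{lk}|^2\le C\la\xi,(H_F+1)\xi\ra.$$
By Bessel's inequality, $\sum|W_{kl}|^2/(1+|k|+|l|)\le C\log\Lambda\,|\p^2f(\Phi)|_{L^2}^2$. The Cauchy--Schwarz inequality, $(\star)$ and Young's inequality now give
$$Y+Y^\dag\ge-\tfrac12(H_F+1)-C\log\Lambda\,|\p^2f(\Phi)|^2_{L^2}\ge-\tfrac12H_F-\tfrac14|df(\Phi)|_{L^2}^2-C(\log\Lambda)^p.$$

Next, $|dW|$ is the norm of the part of $df(\Phi)$ with frequencies $|k|\le\Lambda$. Let $\Phi'$ be the part of $\Phi$ with frequencies $|k|\le\Lambda/\deg f$. Then $df(\Phi')$ has no frequencies above $\Lambda$. Taylor expansion at $\Phi$, $(\star)$ and Young's inequality give
$$|dW|^2\ge|df(\Phi)|_{L^2}^2-|df(\Phi)-df(\Phi')|_{L^2}^2\ge\tfrac34|df(\Phi)|^2_{L^2}-C\oint(1+|\Phi-\Phi'|)^{2p}.$$
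The loop $\Phi-\Phi'$ consists of a bounded number of blocks with $2^\nu\ge c\Lambda$. By Lemma \ref{block}, the last integral has expectation at most $C(1+E/\Lambda)^p$. Finally $|df(\Phi)|_{L^2}^2\ge c|\Phi|^2_{L^2}-C\ge c|z|^2-C$. Insert these bounds in \eqref{H}, and use $\la\psi,H\psi\ra\le E$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{count}]
The operator $H_B+H_F+|z|^2$ is a sum of bosonic and fermionic oscillators. There is a bounded number of them for each positive integer frequency, and there are $2n$ fermionic zero modes. Its heat trace is at most $e^{C/t}$ for $t\le1$. So it has at most $\exp(C\sqrt{E'})$ eigenvalues up to $E'$ on $\F$. On $\F_\Lambda$ there are only $O(\Lambda)$ oscillators, and the number is also at most $(2E')^{C\Lambda}$. By Lemma \ref{free} and the min-max principle, these numbers bound $\dim\V_E$. Since $|F|\le n+H_F$ and $F$ preserves $\V_E$, we also have $|F|\le n+E'$ on $\V_E$.

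By \eqref{rate} we can choose integers $\Lambda_E$ with $3E\le\Lambda_E\le CE^C$ such that
$$\|(H_\Lambda+1)^{-1}-(H_{\Lambda_E}+1)^{-1}\|<\frac1{E+1}-\frac1{3E+1}\qquad\text{for }\Lambda_E\le\Lambda\le\infty.$$
For such $\Lambda$, the projection $\Pi_{3E}^{\Lambda_E}$ is injective on the space $\V_E$ of $H_\Lambda$, and it commutes with $F$. Lemma \ref{free}, at cutoff $\Lambda_E$ and energy $3E$, holds with $E'\le CE$. This proves the claim, with $\kappa=\frac12$, for $\Lambda\ge\Lambda_E$.

For $\Lambda<\Lambda_E$ we have $(\log\Lambda)^p\le CE$, so $E'\le CE^p$. If $\Lambda\ge E^{1-1/p}$, then even $E'\le CE$, and the first count applies. Otherwise the second count gives $\log\dim\V_E\le CE^{1-1/p}\log(2E)$. So any $\kappa\in(1-1/p,1)$ works.
\end{proof}

\end{document}
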